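\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\qed}{\nopagebreak\hspace*{\fill}$\square$\medskip}
\newcommand{\pf}[1]{\noindent{\bf Proof#1}\ }
\newcommand{\La}{\Lambda}
\newcommand{\Ga}{\Gamma}
\newcommand{\De}{\Delta}
\newcommand{\de}{\delta}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{{\mathbb E}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\B}{{\mathbb B}}
\newcommand{\Ci}{{\cal C}}
\newcommand{\Gi}{{\cal G}}
\newcommand{\Wi}{{\cal W}}
\newcommand{\sub}{\subset}
\newcommand{\beh}{\setminus}

\begin{document}

\title{The critical contact process on a transitive graph dies out}
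\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
We prove that the critical contact process dies out on every infinite, connected, vertex-transitive graph of finite degree. The same holds, for arbitrary summable and irreducible infection rates, on every countable group that is not locally finite, while every infinite locally finite group carries a counterexample. We also prove that a surviving symmetric process on a group of exponential growth has a positive exponential growth rate, even if the group is amenable.
\end{abstract}

\section{Introduction and main results}

\subsection{Introduction}

Swart \cite{Swa09} studied contact processes on countable groups through the exponential growth rate $r$ of the expected number of infected sites. The central part of his main theorem says that on a nonamenable group, under a strengthened irreducibility condition, survival implies $r>0$. He deduced that the critical process on such a group dies out, and suggested that survival should imply $r>0$ also on amenable groups of exponential growth.

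Extinction at criticality was known earlier on regular trees \cite{Pem92,MSZ94} and for finite range rates on $\Z^d$ \cite{BG90,BG94}. Bethuelsen and Namugera \cite{BN26} recently extended the result on $\Z^d$ to certain long range rates, under assumptions on their tails. The phase transition is sharp in great generality \cite{AJ07,Swa18}, but this does not determine what happens at the critical point, and Campailla and Swart \cite{CS26} record that question as open for general groups. On graphs that are not transitive, the critical process can survive \cite{BSV20}. The corresponding problem for unoriented bond percolation was solved in \cite{Hut16} for graphs of exponential growth, and a solution for all quasi-transitive graphs is given in the preprint \cite{OAI26}. We make no use of these two results.

In this paper we settle the problem for the contact process on transitive graphs, and we determine exactly on which groups the critical process always dies out. For symmetric rates, we also confirm Swart's suggestion about groups of exponential growth.

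\subsection{Set-up}

By a {\em lattice} we mean a countably infinite set $\La$, with an origin $0$, together with a transitive group $\Ga$ of permutations of $\La$. We assume that $\Ga$ is closed under pointwise limits and that each stabilizer $\Ga_i$ has finite orbits, so that $\Ga_i$ is compact. There are two main examples: a group acting on itself from the left, and a connected vertex-transitive graph of finite degree with its automorphism group.

We call a lattice {\em hierarchical} if every $\Ga$-invariant graph of finite degree on $\La$ has finite components. The lattices of the second example are never hierarchical. A group is hierarchical if and only if it is {\em locally finite}, that is, all its finitely generated subgroups are finite.

{\em Infection rates} are numbers $a(i,j)\geq0$ such that
\[
a(\ga i,\ga j)=a(i,j)\quad(\ga\in\Ga),\qquad |a|:=\sum_ja(0,j)<\infty.
\]
They are {\em irreducible} if the unoriented graph formed by the pairs with $a(i,j)>0$ is connected. We set $a^\dagger(i,j):=a(j,i)$ and call $a$ {\em symmetric} if $a=a^\dagger$.

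In the $(\La,a,\de)$-contact process, an infected site $i$ infects $j$ at rate $a(i,j)$ and recovers at rate $\de\geq0$. For finite $A\sub\La$, let $\eta^A_t$ be the infected set at time $t$ when $\eta^A_0=A$, and let $\tau^A$ be the extinction time. We write $\eta^i,\tau^i$ if $A=\{i\}$, and put
\[
\theta(a,\de):=\P[\tau^0=\infty],\qquad
\de_{\rm c}(a):=\sup\{\de:\theta(a,\de)>0\},\qquad
r(a,\de):=\lim_{t\to\infty}\tfrac1t\log\E\big[|\eta^0_t|\big].
\]
The limit exists by subadditivity, and $\de_{\rm c}\leq|a|$. The process {\em survives} if $\theta>0$ and {\em dies out} otherwise. It {\em survives locally} if, with positive probability, $0\in\eta^0_t$ for arbitrarily large $t$. The distance between parameters $(a,\de)$ and $(a',\de')$ is $\sum_j|a(0,j)-a'(0,j)|+|\de-\de'|$.

\subsection{The critical process}

\begin{theorem}{\bf(Continuity of the survival probability)}\label{T:cont}
Let $\La$ be a lattice that is not hierarchical, let $a$ be irreducible, and let $\de\geq0$. Then $\theta$ is continuous at $(a,\de)$, jointly in both arguments. If $\theta(a,\de)>0$, then there is a $c>0$ such that for all large $t$,
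\begin{equation}\label{tail}
\sup_A\P[t<\tau^A<\infty]\leq\exp\big(-e^{c\sqrt{\log t}}\big).
\end{equation}
\end{theorem}
No symmetry, moment, growth, or unimodularity assumption is made.

\begin{corollary}{\bf(The critical process dies out)}\label{C:crit}
Let $\La$ and $a$ be as in Theorem~\ref{T:cont}.
\begin{itemize}
\item[\rm(a)] $\de_{\rm c}>0$, and the $(\La,a,\de_{\rm c})$-contact process dies out.
\item[\rm(b)] If $\theta(a,\de)>0$, then $\theta(a',\de)>0$ for some $a'\leq a$ such that $a'(0,\cdot\,)$ has finite support.
\item[\rm(c)] If $\La$ is a group, then $\theta(a,\de)>0$ if and only if $\theta(a^\dagger,\de)>0$.
\end{itemize}
\end{corollary}
Parts (a) and (b) are immediate, since $\theta(a,0)=1$. Part (c) follows from (a) and $\de_{\rm c}(a)=\de_{\rm c}(a^\dagger)$. This equality holds because on groups $r(a,\de)=r(a^\dagger,\de)$ \cite[Thm~1.2~(a)]{Swa09}, and $r<0$ if and only if $\de>\de_{\rm c}$ \cite{Swa18}.

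For groups, the assumption on the lattice cannot be weakened.

\begin{theorem}{\bf(Survival at criticality)}\label{T:ex}
Every countably infinite, locally finite group admits symmetric irreducible infection rates $a$ such that $\de_{\rm c}(a)=1$ and $\theta(a,1)\geq\frac12$.
\end{theorem}

\subsection{The exponential growth rate}

In a finitely generated group, let $\B_n$ be the ball of radius $n$ around $0$ in a Cayley graph. The growth is {\em exponential} if $|\B_n|\geq e^{cn}$, and {\em at least cubic} if $|\B_n|\geq cn^3$, for some $c>0$ and all $n$.

\begin{theorem}{\bf(Growth of surviving processes)}\label{T:growth}
Let $\La$ be a countably infinite group, let $a$ be irreducible, and assume that the $(\La,a,\de)$-contact process survives.
\begin{itemize}
\item[\rm(a)] If $\La$ is nonamenable, then $r>0$.
\item[\rm(b)] If $a$ is symmetric and $\La$ has a finitely generated subgroup of exponential growth, then $r>0$.
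\item[\rm(c)] If $a$ is symmetric, and $\La$ is amenable and has a finitely generated subgroup of at least cubic growth, then the process survives locally.
\end{itemize}
\end{theorem}
Part (a) is \cite[Thm~1.2~(f)]{Swa09} without the strengthened irreducibility condition. The main statement is (b). By \cite[Thm~1.2~(e)]{Swa09}, $r\leq0$ if $\La$ is finitely generated of subexponential growth and $a$ has an exponential moment. Hence, for a surviving symmetric process with an exponential moment on a finitely generated group, {\em $r>0$ if and only if the group has exponential growth}. Part (c) shows that on the lamplighter group, for example, the process grows exponentially as it does on a tree, but has no intermediate phase of global survival with local extinction.

\subsection{Discussion, open problems, and outline}

The proof of Theorem~\ref{T:cont} uses no block construction. We show that if late extinction is unlikely on one time scale, then it is much less likely on the next. The only geometric input is that convolution spreads out a probability law, unless the law is trapped by something like a finite subgroup. A correlation inequality of van den Berg, H\"aggstr\"om, and Kahn \cite{BHK06} converts this spread into many infected sites that hardly compete with each other, and extinction requires that all of them fail.

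For Theorem~\ref{T:growth}~(b) and (c), we show that the process survives for a very long time inside suitable F\o lner sets. Symmetry is used to reflect part of the graphical representation in time.

The following problems remain open.
\begin{enumerate}
\item Problem~6 of \cite{Swa09} asks whether survival and $r(a,0)>0$ imply $r(a,\de)>0$. We settle this for symmetric rates with an exponential moment on finitely generated groups. We do not settle it for asymmetric rates on amenable groups, or when $r(a,0)>0$ is due only to heavy tails.
\item Extend Theorem~\ref{T:growth}~(c) to all groups that are virtually $\Z$ or $\Z^2$.
\end{enumerate}
Section~\ref{S:basic} collects our tools. Theorems~\ref{T:cont} and \ref{T:ex} are proved in Section~\ref{S:crit}, and Theorem~\ref{T:growth} in Section~\ref{S:growth}. The letters $c,C$ denote positive constants that may change from line to line.

\section{Construction and basic properties}\label{S:basic}

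\subsection{Graphical representation}

On $\La\times[0,\infty)$, we place recovery marks at rate $\de$ at each site, and arrows from $i$ to $j$ at rate $a(i,j)$. A {\em path} moves upwards in time, may use arrows, and meets no recovery marks. Then $\eta^A_t$ is the set of sites reached at time $t$ by paths from $A\times\{0\}$. The process {\em restricted to} $D\sub\La$ uses only paths inside $D$.

The {\em cluster} $\Ci:=\{(i,u):i\in\eta^A_u,\ u\leq t\}$ is determined by the arrows starting in it and the recovery marks in its closure. Therefore:
\begin{equation}\label{fresh}
\mbox{given $\Ci$, the paths avoiding $\Ci$ have the same law as in an independent representation.}
\end{equation}
A function is {\em increasing} if adding arrows and deleting recovery marks does not decrease it. {\em Harris' inequality} says that increasing functions are positively correlated. For this inequality, and for the formulas of Mecke and Russo, see \cite{LaP17}. We also need the following result from \cite[Section~3]{BHK06}: for each $W\sub\La$,
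\begin{equation}\label{BHK}
\mbox{given $\eta^A_t\cap W=\emptyset$, increasing functions of $\eta^A_t$ are positively correlated.}
\end{equation}
It suffices to know this for finite sets of sites, since only finitely many sites are visited by time $t$.

For a family $\Gi$ of finite nonempty sets, we write $A\succ\Gi$ if $A$ contains a member of $\Gi$.

\begin{lemma}{\bf(Adding initial sites)}\label{L:add}
For finite $A,B\sub\La$,
\[
\P[\eta^{A\cup B}_t\not\succ\Gi]\leq\P[\eta^A_t\not\succ\Gi]\;\P[\eta^B_t\beh\eta^A_t\not\succ\Gi].
\]
\end{lemma}
\pf{} Let $\Ci$ be the cluster of $A$. The set $\eta^B_t\beh\eta^A_t$ consists of the endpoints of the paths from $B\times\{0\}$ that avoid $\Ci$. By (\ref{fresh}), $g(\Ci):=\P[\eta^B_t\beh\eta^A_t\not\succ\Gi\,|\,\Ci]$ is increasing in $\Ci$. The left-hand side is at most $\E[g(\Ci);\,\eta^A_t\not\succ\Gi]$, and Harris' inequality gives the claim.\qed

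The next lemma adapts an idea of Liggett and Steif \cite{LS06}, who used (\ref{BHK}) to dominate product measures. Part (a) is the usual greedy construction for submodular functions.

\begin{lemma}{\bf(Hitting function)}\label{L:hit}
Let $\de,t>0$, let $A$ be finite, and let $h$ map $\La$ to a countable set $X$. Put $Z:=h(\eta^A_t)$ and $\psi(V):=-\log\P[Z\cap V=\emptyset]$ for $V\sub X$.
\begin{itemize}
\item[\rm(a)] There is a finite measure $w$ on $X$ with $w(X)=\psi(X)$ and $w(V)\leq\psi(V)$ for all $V$.
\item[\rm(b)] Let $X$ carry a graph with degrees at most $d$, and assume that $\psi(X\beh S)\geq k$ whenever $|S|\leq m(d+1)$. Then $Z$ contains $m$ distinct, pairwise nonadjacent points with probability at least $1-2^me^{-k/2}$.
\end{itemize}
\end{lemma}
\pf{} The function $\psi$ is finite, increasing, and continuous along increasing sequences of sets. By (\ref{BHK}), the increment
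\[
\psi(V\cup\{x\})-\psi(V)=-\log\P[x\notin Z\,|\,Z\cap V=\emptyset]
\]
is nonincreasing in $V$. Enumerate $X=\{x_1,x_2,\ldots\}$ and let $w(\{x_n\})$ be this increment for $x=x_n$ and $V=\{x_1,\ldots,x_{n-1}\}$. Then (a) follows by telescoping.

For (b), we go through $x_1,x_2,\ldots$ and test whether each point lies in $Z$. We skip the neighbors of points already found in $Z$, and stop when $m$ points have been found. Let $V$ be the set of points so far found not to be in $Z$. By (\ref{BHK}), the conditional probability $\pi$ that the next tested point $x$ lies in $Z$ satisfies $1-\pi\leq e^{\psi(V)-\psi(V\cup\{x\})}$.

Starting from $1$, multiply by $\frac12$ at each positive test and by $(1-\pi)^{-1/2}$ at each negative test. This gives a nonnegative supermartingale, since $\pi/2+\sqrt{1-\pi}\leq1$. If fewer than $m$ points are ever found, then the final set $V$ omits at most $m(d+1)$ points, and the limit of the supermartingale is at least $2^{-m}e^{\psi(V)/2}\geq2^{-m}e^{k/2}$. Now apply Markov's inequality.\qed

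\subsection{Invariant kernels}\label{S:ker}

Here $\La$ is not hierarchical and $a$ is irreducible. Put $\mu(i,j):=|\Ga_ij|/|\Ga_ji|$. This function is $\Ga$-invariant and satisfies $\mu(i,j)\mu(j,k)=\mu(i,k)$. If $\mu\equiv1$, the lattice is {\em unimodular}, and then $\sum_jf(0,j)=\sum_jf(j,0)$ for every invariant $f\geq0$. See \cite[Section~8.2]{LP16}. Groups are unimodular.

In the unimodular case, let $X:=\La$ and let $h$ be the identity. Otherwise, let $h(i):=\mu(0,i)$ and $X:=h(\La)$. Then $h(\ga i)=h(\ga0)h(i)$, so $X$ is a subgroup of $(0,\infty)$ on which $\Ga$ acts by multiplication. In both cases $h$ commutes with $\Ga$, and an invariant function of $(i,y)\in\La\times X$ depends on $i$ only through $h(i)$.

A {\em kernel} is a $\Ga$-invariant function $P:X\times X\to[0,\infty)$ with finite row sum $|P|$. It is {\em Markov} if $|P|=1$. We write $\|P\|$ for the $\ell^2$-norm of a row. By our choice of $X$, {\em the column sums of a kernel equal its row sums}. By Cauchy--Schwarz, it follows that
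\begin{equation}\label{schur}
\|PR\|\leq\|P\|\,|R|.
\end{equation}

For $\alpha>0$, let $J_0(h(i),\cdot\,)$ be the law of $h(j)$ when $j$ is uniform on the finite set $\{j:a(i,j)\geq\alpha\}$. We fix $\alpha$ so small that the graph of pairs with $J_0(x,y)>0$ has infinite components. In the unimodular case this is possible because some invariant graph of finite degree has infinite components, and each of its finitely many types of edges can be bridged by finitely many pairs with positive rates. In the other case, irreducibility gives a pair with $a(i,j)>0$ and $\mu(i,j)\neq1$, which suffices. Let $J:=\frac12(I+J_0)$, where $I$ is the identity.

The next lemma is a relative of Fournier's theorem \cite{Fou77} that near equality in Young's inequality requires a compact open subgroup.

\begin{lemma}{\bf(Convolution spreads)}\label{L:gain}
There is a $c>0$ such that $\|PJP\|\leq(1-c)\|P\|$ for every Markov kernel $P$.
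\end{lemma}
\pf{} Put $e_x:=P(x,\cdot\,)/\|P\|$ and $d(x,y):=\|e_x-e_y\|_2$. This is an invariant pseudometric, so its closed balls of radius $\rho$ have a common size $v(\rho)$. Fix $o\in X$. If $U,U'$ are independent with law $PJ(o,\cdot\,)$, then
\[
\eps:=\E[d(U,U')^2]=2-2\|PJP\|^2/\|P\|^2.
\]
We derive a contradiction if $\eps$ is below a constant that does not depend on $P$.

Let $V,V'$ be independent with law $P(o,\cdot\,)$, and let $V''$ be obtained from $V'$ by a step of $J_0$. Then $\E[d(V,V')^2]\leq4\eps$ and $\E[d(V,V'')^2]\leq4\eps$. By invariance, for every $x$,
\[
\sum_yJ_0(x,y)d(x,y)^2=\E[d(V',V'')^2]\leq16\eps.
\]
The nonzero entries of $J_0$ are at least $\alpha/|a|$. So for small $\eps$, we have $d(x,y)\leq0.2$ whenever $J_0(x,y)>0$.

Also, $\P[d(V,V')>0.1]\leq400\eps\leq0.1$. Hence some ball of radius $0.1$ has $P(o,\cdot\,)$-mass at least $0.9$, and $v(0.1)\geq0.81\|P\|^{-2}$ by Cauchy--Schwarz. On the other hand, $\sum_y\langle e_o,e_y\rangle=\|P\|^{-2}$, since the column sums of $P$ are one. As $\langle e_o,e_y\rangle\geq\frac78$ when $d(o,y)\leq0.5$, we get
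\[
v(0.5)\leq\tfrac87\|P\|^{-2}<2v(0.1).
\]
If $d(x,y)\leq0.4$, then the balls of radius $0.1$ around $x$ and $y$ lie in a ball of radius $0.5$. They therefore intersect, and $d(x,y)\leq0.2$. By induction along edges, the infinite $J_0$-component of $o$ lies in the finite ball of radius $0.2$ around $o$, a contradiction.\qed

\section{The critical process}\label{S:crit}

\subsection{A finite time criterion}

Put $q_n:=\sup_{|A|=n}\P[\tau^A<\infty]$.

\begin{lemma}{\bf(Large sets survive)}\label{L:large}
If $a$ is irreducible and $\theta>0$, then $q_n\to0$, and $|\eta^0_t|\to\infty$ a.s.\ on $\{\tau^0=\infty\}$.
\end{lemma}
\pf{} Let $0<\eps<\theta/4$. Choose an event $E_0$ that depends only on the marks and outgoing arrows at finitely many sites, and differs from $\{\tau^0=\infty\}$ with probability at most $\eps$. Transport it to an event $E_i$ at each site $i$. Since stabilizers have finite orbits, every sufficiently large $A$ contains $k$ sites whose events $E_i$ are independent. With probability tending to one as $k\to\infty$, at least $k\theta/2$ of these events occur. The probability that $E_i\cap\{\tau^i<\infty\}$ occurs for at least $k\theta/2$ of the sites is at most $2\eps/\theta$. This proves $q_n\to0$.

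For $\de>0$, the second claim holds because a set of bounded size dies within unit time with probability bounded from below. For $\de=0$, we need that the set $R(i)$ of sites that can be reached from $i$ is infinite. Otherwise $a(i,j)>0$ would imply $R(j)=R(i)$, since $R(j)\sub R(i)$ and the sizes agree. By irreducibility this gives $R(0)=\La$, which is infinite.\qed

Until the end of Section~\ref{S:step}, we fix $(a,\de)$ as in Theorem~\ref{T:cont}, with $\theta(a,\de)>0$. Set
\[
\theta_0:=\tfrac12\theta(a,\de),\qquad\eps_0:=\tfrac13e^{-120/\theta_0}.
\]
Choose $n_0$ with $q_{n_0}<\eps_0/2$, and call a set of $n_0$ sites a {\em seed}. By Lemma~\ref{L:large}, we can choose $u_0\geq1$ and a finite $\Ga_0$-invariant set $\De\ni0$ such that:
\begin{itemize}
\item[(H1)] The process started in $\{0\}$ and restricted to $\De$ contains a seed at time $u_0$ with probability greater than $\theta_0$.
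\end{itemize}
We write $\De_i:=\ga\De$, where $\ga0=i$. For $T\geq u_0$ and $K\geq1$, put $L:=e^{\sqrt K}$. We say that a contact process satisfies $H(T,K)$ if (H1) holds and
\begin{itemize}
\item[(H2)] $\P[\tau^B\leq T]\leq\eps_0-2e^{-K}$ for every seed $B$,
\item[(H3)] $\P[T<\tau^A\leq LT]\leq e^{-K}$ for every finite $A$.
\end{itemize}
Call $(a',\de')$ {\em admissible} if $\de'\leq\de+1$, and $a'(i,j)\geq\alpha/2$ whenever $a(i,j)\geq\alpha$. Here $\alpha$ is as in Section~\ref{S:ker}.

\begin{proposition}{\bf(Induction step)}\label{P:step}
There are constants $b,K_0\geq2$ such that for all admissible parameters, all $K\geq K_0$, and all $T\geq u_0$, condition $H(T,K)$ implies $H(K^bT,2K)$.
\end{proposition}
We first show that this implies the theorem.\medskip

\pf{ of Theorem~\ref{T:cont}} Two processes started in $A$, with parameters $(a,\de)$ and $(a',\de')$ at distance $\eps$, can be coupled to agree up to time $t$ except with probability at most $\eps|A|te^{|a|t}$. In particular, $\P[\tau^0>t]$ is continuous in the parameters. So $\theta$ is upper semicontinuous, and it is continuous wherever it vanishes.

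Now let $\theta(a,\de)>0$. Increase $K_0$ so that $4e^{-K}\leq\eps_0$ and $K^b\leq e^{\sqrt K}$ for all $K\geq K_0$. Choose $n_1\geq n_0$ with $q_{n_1}<e^{-K_0}$, and then $T_0\geq u_0$ with $n_1\P[T_0<\tau^0<\infty]<e^{-K_0}$. We claim that $H(T_0,K_0)$ holds on a neighborhood of $(a,\de)$. For (H1) and (H2) this follows from the coupling. For (H3) with $|A|\leq n_1$ it follows from the coupling and $\tau^A=\max_{i\in A}\tau^i$. For larger $A$, we bound the probability in (H3) by $\P[\tau^{A'}\leq LT_0]$, where $A'\sub A$ has size $n_1$, and apply the coupling to $A'$.

Put $K_j:=2^jK_0$ and $T_{j+1}:=K_j^bT_j$. By Proposition~\ref{P:step}, all conditions $H(T_j,K_j)$ hold on one fixed neighborhood of $(a,\de)$. Summing (H3), we find that on this neighborhood
\[
\P[T_j<\tau^A<\infty]\leq2e^{-K_j}\qquad(j\geq0).
\]
Thus $\theta$ is there a uniform limit of the continuous functions $\P[\tau^0>T_j]$. Since $T_j\leq e^{Cj^2}$ for $j\geq1$, we also obtain (\ref{tail}).\qed

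It remains to prove Proposition~\ref{P:step}. In Sections~\ref{S:spread} and \ref{S:step}, $\P$ refers to admissible parameters $(a',\de')$ that satisfy $H(T,K)$, with $K$ large. We assume $\de'>0$, as the claim is otherwise trivial. {\em Constants do not depend on $K$, $T$, or $(a',\de')$.} By (H1)--(H3),
\begin{equation}\label{alive}
\P[\tau^B\leq LT]\leq\eps_0-e^{-K}\quad\mbox{for every seed }B,\qquad
\P[\tau^0>LT]\geq\theta_1:=\theta_0/2.
\end{equation}
Call a finite set $A$ {\em strong} if $\P[\tau^A\leq(L-1)T]\leq e^{-K/2}$. By (H3) and Markov's inequality, for every finite $A$,
\begin{equation}\label{strong}
\P[\eta^A_T\mbox{ is nonempty and not strong}]\leq e^{-K/2}.
\end{equation}

\subsection{Spreading out}\label{S:spread}

A {\em rule} of duration $s$ uses the graphical representation up to time $s$, and independent randomness, to select either a site $Y\in\eta^0_s$ or nothing. To {\em run} a rule from $(i,u)$, we shift it in time by $u$ and transport it by an independent element of $\{\ga\in\Ga:\ga0=i\}$, chosen according to Haar measure. A Markov kernel $P$ is {\em $(s,p)$-attainable} if some rule of duration $s$, when run from a site $i$, satisfies
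\[
\P[Y\mbox{ is selected and }h(Y)=y]=pP(h(i),y)\qquad(y\in X).
\]
Thus a row of $P$ is an average of translates of the conditional law of $h(Y)$ under the original rule, so its $\ell^2$-norm is at most that of this law. We can always lower $p$ by discarding $Y$ at random.

If $P$ is $(s,p)$-attainable and $P'$ is $(s',p')$-attainable, then $PP'$ is $(s+s',pp')$-attainable: run the second rule from the site selected by the first. The kernel $J$ is $(1,c)$-attainable, because by admissibility $\P[j\in\eta^0_1]\geq c$ if $j=0$ or $a(0,j)\geq\alpha$. Put $p_0:=\theta_1^2/2$.

\begin{lemma}{\bf(Spreading in polynomial time)}\label{L:poly}
There is a constant $C$ with the following property. Let $P$ be $(s,p)$-attainable, $s\geq1$, $M\geq2$, and $CM^Cs/p\leq LT$. Then some $P'$ with $\|P'\|\leq\|P\|/M$ is $(u,p_0)$-attainable for some $u\leq CM^Cs/p$.
\end{lemma}
\pf{} We first bring the success probability to $p_0$ without increasing the norm. Put $n:=\lceil p^{-1}\log(2/\theta_1)\rceil$. At the times $0,s,\ldots,(n-1)s$, run the given rule from some infected site, until a run selects a site $Y$. By (\ref{alive}), this happens with probability at least $\theta_1-(1-p)^n\geq\theta_1/2$. Then select a uniform descendant of $Y$ at time $ns$, if there is one. The total success probability is at least $p_0$.

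The resulting subprobability law on $X$ is a nonnegative combination of rows of kernels $PR_k$, where the kernel $R_k$ describes the last step when the $k$-th run is the successful one. By (\ref{schur}), each such row has $\ell^2$-norm at most $\|P\|$ times its mass. So the same holds for the combination. Hence some kernel of norm at most $\|P\|$ is $(ns,p_0)$-attainable.

If $Q$ is $(u,p_0)$-attainable with $u\geq1$, then $QJQ$ is $(2u+1,cp_0^2)$-attainable. By Lemma~\ref{L:gain} and the first part, some kernel of norm at most $(1-c)\|Q\|$ is $(Cu,p_0)$-attainable. It suffices to repeat this $O(\log M)$ times.\qed

For $T\leq s\leq LT$, let $N(s)$ be the smallest size of a set $S\sub X$ such that
\begin{equation}\label{conf}
\P[h(\eta^0_s)\not\sub S]\leq K^{-2}.
\end{equation}
This number is finite, and $N(s)\geq1$ by (\ref{alive}).

\begin{lemma}{\bf(Escape from small sets)}\label{L:esc}
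There is a constant $b_1\geq1$ such that if $s\geq T$ and $\frac12K^{b_1}s\leq t\leq(L-1)T$, then
\[
\P[h(\eta^A_t)\sub S]\leq e^{-K/5}
\]
for every strong $A$ and every $S\sub X$ with $|S|\leq K^5N(s)$.
\end{lemma}
\pf{} Write $N=N(s)$. We construct a rule of duration $s$ by going through the points $x\in X$ in order. Consider the event that $x\in h(\eta^0_s)$ and nothing has been selected yet. On this event we select an infected site in $h^{-1}(x)$. If the event has probability more than $K^{-2}/N$, we do so only on a randomized subevent of exactly that probability, and call $x$ saturated.

If at least $N$ points are saturated, the rule succeeds with probability at least $K^{-2}$. If not, the same is true by the minimality of $N$, since the rule succeeds whenever $h(\eta^0_s)$ contains an unsaturated point. So the conditional law of $h(Y)$ has atoms at most $1/N$, and some kernel of norm at most $N^{-1/2}$ is $(s,K^{-2})$-attainable. Lemma~\ref{L:poly} with $M=K^3$ now gives a $(u,p_0)$-attainable $P$ with
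\begin{equation}\label{thin}
u\leq K^Cs,\qquad|S|^{1/2}\|P\|\leq K^{-1/2}.
\end{equation}

We perform trials in consecutive time intervals of length $u+T$, as long as $\eta^A$ is alive. In a trial, we run the rule for $P$ from an infected site $i$. If a site $Y$ is selected, we let $A'$ be the set of its descendants $T$ time units later. Let $t'>0$ be the time that then remains until $t$, and let $\psi$ be the hitting function of $h(\eta^{A'}_{t'})$, as in Lemma~\ref{L:hit}. The trial {\em succeeds} if $\psi(X\beh S)\geq K/4$. This is known at the end of the trial.

We bound the success probability, conditionally on the past and on a site $Y$ being selected. By (\ref{alive}) and (\ref{strong}), $A'$ is strong with probability at least $\theta_1/2$. In that case $\psi(X)\geq K/2$, and we draw an auxiliary point $x\in X$ with law $w/w(X)$, where $w$ is as in Lemma~\ref{L:hit}~(a). We transport the choice of $w$ from $0$ to $Y$ in the same way as a rule. Then the step from $h(Y)$ to $x$ is described by a kernel $R$ with $|R|\leq1$. By (\ref{schur}) and (\ref{thin}),
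\[
\P[A'\mbox{ is strong and }x\in S]=\sum_{y\in S}PR(h(i),y)\leq K^{-1/2}.
\]
If $A'$ is strong and the trial fails, then $w(X\beh S)<K/4\leq w(X)/2$, so $x\in S$ with conditional probability at least $\frac12$. Altogether, each trial succeeds with probability at least $p_0(\theta_1/2-2K^{-1/2})\geq c$.

For $b_1$ large enough, $\lceil K/c\rceil$ trials end strictly before $t$. After a successful trial, the conditional probability that $h(\eta^A_t)\sub S$ is at most $e^{-K/4}$. Adding the probabilities that the process dies and that all trials fail, we obtain the bound $e^{-K/4}+e^{-K/2}+e^{-K}\leq e^{-K/5}$.\qed

\subsection{The induction step}\label{S:step}

\begin{lemma}{\bf(Many separated seeds)}\label{L:key}
Let $s\geq T$ and $s':=K^{b_1}s\leq(L-1)T$. Let $\Gi$ be a $\Ga$-invariant family of nonempty sets of size at most $n_0K$, such that $\P[\eta^B_s\not\succ\Gi]\leq2\eps_0$ for every seed $B$. Put
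\[
\Gi':=\big\{A:|A|\leq n_0K,\ \P[\eta^A_s\not\succ\Gi]\leq e^{-3K}\big\}.
\]
Then, with $c_1:=\theta_0/200$, every finite $A$ satisfies
\[
\P[\eta^A_{s'}\neq\emptyset,\ \eta^A_{s'}\not\succ\Gi']\leq e^{-c_1K}.
\]
\end{lemma}
\pf{} For a seed $B$, let $W^B$ be a uniformly chosen member of $\Gi$ contained in $\eta^B_s$, with $W^B:=\emptyset$ if there is none. Let $S$ be a set of size $N=N(s)$ satisfying (\ref{conf}). For $j\in\La$, put $S_j:=\ga_jS$, where $\ga_j$ is Haar distributed on $\{\ga:\ga0=j\}$ and independent of everything else. Define kernels by
\begin{align*}
P_1(h(i),y)&:=1_{\{y\in h(\De_i)\}}+\sum_{{\rm seeds}\ B\sub\De_i}\P[y\in h(W^B)],\\
P_2(h(i),y)&:=1_{\{y\in h(\De_i)\}}+\sum_{j\in\De_i}\P[y\in S_j].
\end{align*}
Then $|P_1|\leq CK$ and $|P_2|\leq CN$. So the kernel $Q(x,x'):=\sum_yP_1(x,y)P_2(x',y)$ has row and column sums at most $CKN$. Call $x\neq x'$ adjacent if $Q(x,x')$ or $Q(x',x)$ exceeds $K^{-2}$. This graph has degrees at most $CK^3N$.

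Call sites $i,i'$ {\em separated} if $h(i)$ and $h(i')$ are distinct and nonadjacent. Then $\De_i\cap\De_{i'}=\emptyset$, and for seeds $B\sub\De_i$ and $B'\sub\De_{i'}$,
\[
\P[W^B\cap\eta^{B'}_s\neq\emptyset]
\leq\sum_{j\in B'}\Big(\P[h(\eta^j_s)\not\sub S_j]+\P[h(W^B)\cap S_j\neq\emptyset]\Big)
\leq(n_0+1)K^{-2}.
\]
Put $m:=\lceil K/20\rceil$. Suppose that $i_1,\ldots,i_\ell$ are pairwise separated, with $\theta_0m/2\leq\ell\leq m$, and that $B_k\sub\De_{i_k}$ are seeds. Applying Lemma~\ref{L:add} repeatedly, we get
\[
\P[\eta^{B_1\cup\cdots\cup B_\ell}_s\not\succ\Gi]
\leq\big(2\eps_0+m(n_0+1)K^{-2}\big)^\ell\leq(3\eps_0)^\ell\leq e^{-3K}.
\]
Thus $B_1\cup\cdots\cup B_\ell\in\Gi'$.

We produce such a set in three stages. By (\ref{strong}), $\eta^A_T$ is empty or strong, except with probability $e^{-K/2}$. If it is strong, we apply Lemma~\ref{L:esc} with $t=s'-T-u_0$, and then Lemma~\ref{L:hit}~(b). They show that $\eta^A_{s'-u_0}$ contains $m$ pairwise separated sites, except with probability $2^me^{-K/10}\leq e^{-K/20}$. Finally, by (H1), each of these sites $i$ independently produces a seed in $\De_i$ at time $s'$ with probability at least $\theta_0$. At least $\theta_0m/2$ of them do so, except with probability $e^{-\theta_0m/8}$. For large $K$, the three errors add up to at most $e^{-c_1K}$.\qed

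\pf{ of Proposition~\ref{P:step}} Put $G:=\lceil3/c_1\rceil$ and $s_g:=K^{b_1g}T$ for $0\leq g\leq G$. For large $K$, these times are less than $(L-1)T$. Let $\Gi_0$ be the family of singletons, and let $\Gi_{g+1}$ be the family $\Gi_g'$ of Lemma~\ref{L:key} with $s=s_g$. The hypothesis of that lemma holds for $g=0$ by (\ref{alive}). It holds for larger $g$ by induction, since $\eps_0+e^{-c_1K}\leq2\eps_0$.

Start from any finite set and run the process through consecutive intervals of lengths $s_G,\ldots,s_1,s_0$. Let $A_g$ be the state at the end of the interval of length $s_g$. Suppose that $A_1\neq\emptyset$ and $A_0=\emptyset$. There are two possibilities.
\begin{itemize}
\item For all $g=G,\ldots,1$, we have $A_g\neq\emptyset$ and $A_g\not\succ\Gi_g$. By Lemma~\ref{L:key} and the Markov property, this has probability at most $e^{-c_1KG}\leq e^{-3K}$.
\item For some $0\leq g<G$, we have $A_{g+1}\succ\Gi_{g+1}$ and $A_g\not\succ\Gi_g$. By the definition of $\Gi_{g+1}$, this has probability at most $Ge^{-3K}$.
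\end{itemize}
Let $b:=b_1G+1$, so that $s_1+\cdots+s_G\leq K^bT$. Since the initial set was arbitrary, the Markov property gives
\[
\P[t<\tau^A\leq t+T]\leq(G+1)e^{-3K}\qquad(t\geq K^bT,\ A\mbox{ finite}).
\]
The interval $(K^bT,e^{\sqrt{2K}}K^bT]$ is covered by at most $e^{\sqrt{2K}}K^b$ intervals of this form. For large $K$, this yields (H3) for $(K^bT,2K)$. Condition (H2) for $(K^bT,2K)$ follows from (\ref{alive}), and (H1) is unchanged.\qed

\subsection{Locally finite groups}

The example in Theorem~\ref{T:ex} is built from nested mean field models. A discontinuous transition for percolation on the hierarchical lattice was found in \cite{BH25}. We write $\P_{a,\de}$ to show the parameters, and put $\Sigma:=\int_0^\infty|\eta^0_t|\,dt$.

Let $H$ be a finite subgroup of $\La$, let $a$ be symmetric rates with $a(0,\cdot\,)$ supported in $H$, and let $\beta>0$. Consider the Galton--Watson process whose offspring law is Poisson with random mean $\beta\Sigma$, where $\Sigma$ has its law under $\P_{a,1}$. We call $(H,a,\beta)$ {\em viable} if this process survives with probability greater than $\frac12$.

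\begin{lemma}{\bf(Sensitivity of the lifetime)}\label{L:mf}
Let $(H,a,\beta)$ be viable and let $\de>1$. For a finite subgroup $H'\supset H$ of order $N$, put $a'(i,j):=a(i,j)+\beta N^{-1}1_{\{i^{-1}j\in H'\}}$. Then there are times $t_N\geq1$ such that
\[
\lim_{N\to\infty}\P_{a',\de}[\tau^0>t_N]=0,\qquad
\liminf_{N\to\infty}\P_{a',1}[\tau^0>N^2t_N]>\tfrac12.
\]
\end{lemma}
\pf{} We work on $H'$, with $N$ large. Let $G$ be the generator for the parameters $(a',1)$, and put $\rho_t(A):=\P_{a',1}[\tau^A>t]$.

{\em Step 1: a Lyapunov function.} Put $f(A):=\int_0^\infty e^{-\la t}\E_{a,1}[|\eta^A_t|]\,dt$. By viability, we can fix $\la>0$ so that $\beta f(\{0\})>1$. The function $f$ is additive over left cosets of $H$, has bounded increments, and satisfies $c|A|\leq f(A)\leq C|A|$. An arrow into an empty coset increases $f$ by $f(\{0\})$. So for a small constant $\eps>0$,
\[
Gf(A)\geq\la f(A)-|A|+\beta|A|\big(1-|A||H|/N\big)f(\{0\})\geq\la f(A)\qquad(|A|\leq\eps N).
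\]
Put $g:=e^{-\kappa f}$, with $\kappa>0$ small. Taylor expansion gives $Gg\leq-cg$ when $0<|A|\leq\eps N$, while $g$ is exponentially small in $N$ on larger sets. Hence $Gg\leq-cg+e^{-cN}$ on all nonempty sets. It follows that $\E_{a',1}[g(\eta^A_t);\tau^A>t]\leq e^{-ct}+Ce^{-cN}$, and therefore, after decreasing $\eps$,
\begin{equation}\label{lyap}
1-\rho_t(A)\leq e^{-c|A|}+te^{-cN}\quad(t\geq0),\qquad
\P_{a',1}\big[0<|\eta^A_t|\leq\eps N\big]\leq e^{-cN}\quad(t\geq N).
\end{equation}
As $N\to\infty$, on bounded time intervals, each of the added arrows starts an independent $(a,1)$-process in a new coset with probability tending to one. The limiting branching system grows without bound when the Galton--Watson process survives. Together with the first bound in (\ref{lyap}), this gives $\liminf_N\rho_N(\{0\})>\frac12$.

{\em Step 2: loss of memory.} By duality and symmetry, $\rho_{t+s}(A)$ is the probability that $\eta^A_t$ meets an independent copy of $\eta^{H'}_s$. The law of the latter is invariant under permuting the cosets of $H$ and translating within each coset. Under a uniformly random such map, a set of size at least $\eps N$ misses another such set with probability at most $e^{-cN}$. To see this, reveal the images of $\lfloor\eps N/(2|H|)\rfloor$ occupied cosets in turn: each gives an intersection with conditional probability at least $\eps/(2|H|)$. By (\ref{lyap}),
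\begin{equation}\label{mem}
\rho_{t+s}(A)\geq\rho_t(A)\rho_s(H')-e^{-cN}\qquad(s,t\geq N).
\end{equation}

{\em Step 3: changing the recovery rate.} This step resembles a calculation in \cite{Swa18}. For $\nu>0$, put $u(A):=\E_{a',\de}[e^{-\nu\tau^A}]$. Assume for now that $\nu\leq1$. By Harris' inequality, $u(A)\geq u(A\cup\{i\})\geq u(A)u(\{i\})\geq cu(A)$. For $A\neq\emptyset$, put
\[
D:=\sum_{i\in A}\big(u(A\beh\{i\})-u(A)\big),\qquad
D':=\sum_{i\in A}\sum_ja'(i,j)\big(u(A)-u(A\cup\{j\})\big).
\]
Then $\de D-D'=\nu u$. Hence $D'\leq\de D$ and $Gu=\nu u-(\de-1)D$. By Taylor expansion, for a small $\ga>0$ that does not depend on $N$ or $\nu$,
\[
Gu^{1+\ga}\leq(1+\ga)u^\ga\big(\nu u-(\de-1)D+C\ga(D+D')\big)\leq2\nu u^{1+\ga}.
\]
Optional stopping gives $\E_{a',1}[e^{-2\nu\tau^A}]\leq u(A)^{1+\ga}$.

{\em Step 4: conclusion.} Choose $\nu>0$ so that $u(H')=p:=e^{-\sqrt N}$. Put $s:=\max\{N,1/\nu\}$ and $t_N:=N^2s/p$. Then $\P_{a',\de}[\tau^{H'}\leq Ns]\geq p-e^{-N}\geq p/2$, so
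\[
\P_{a',\de}[\tau^0>t_N]\leq(1-p/2)^{\lfloor N/p\rfloor}\longrightarrow0.
\]
On the other hand, $1-\rho_s(H')\leq e^2p^{1+\ga}$. This follows from Step~3 if $s=1/\nu$, and from (\ref{lyap}) if $s=N$. Using (\ref{mem}) $n:=\lceil N^4/p\rceil$ times, we get
\[
\rho_{N^2t_N}(\{0\})\geq\rho_N(\{0\})-n\big(e^2p^{1+\ga}+e^{-cN}\big)=\rho_N(\{0\})-o(1).
\]
Step~1 completes the proof.\qed

\pf{ of Theorem~\ref{T:ex}} Let $H_0:=\{0\}$ and $a_0:=0$, and take $\beta_0$ so large that $(H_0,a_0,\beta_0)$ is viable. Given a viable triple with index $k-1$, apply Lemma~\ref{L:mf} with $\de=1+1/k$ and put
\[
H_k:=H',\qquad a_k:=a',\qquad\beta_k:=N^{-3/2}/t_N.
\]
Note that $\tau^0\leq\Sigma\leq N\tau^0$. So under $\P_{a_k,1}$, we have $\beta_k\Sigma\geq\sqrt N$ with a probability whose lower limit exceeds $\frac12$. Under $\P_{a_k,1+1/k}$, we have $\beta_k\Sigma\to0$ in probability. Taking $H'$ large, we can therefore arrange that $(H_k,a_k,\beta_k)$ is viable, that $H_k\uparrow\La$, and that
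\[
\beta_k\leq\beta_{k-1}/2,\qquad\P_{a_k,1}[\tau^0>k]\geq\tfrac12,\qquad
\E_{a_k,1+1/k}\big[1-e^{-2\beta_k\Sigma}\big]\leq1/k.
\]
The increasing limit $a:=\lim_ka_k$ is summable, symmetric, and strictly positive, and $\theta(a,1)\geq\frac12$. The $a_k$-process lives on a finite set. So the $a$-process can survive only if one of the remaining arrows, which have total rate at most $2\beta_k$ per site, starts in the $a_k$-cluster. Hence $\theta(a,1+1/k)\leq1/k$ for all $k$. By monotonicity, $\theta(a,\de)=0$ for every $\de>1$.\qed

\section{The exponential growth rate}\label{S:growth}

\subsection{Nonamenable lattices}

\pf{ of Theorem~\ref{T:growth}~(a)} Choose a finite set $F$, consisting of $0$ and of sites $i$ with $a(0,i)>0$, that generates a nonamenable subgroup. Then $|UF^{-1}|\geq(1+c)|U|$ for some $c>0$ and all finite $U$. Fix $\eps>0$ with $(1-\eps)(1+c)>1$, and take $B:=F^n$ so large that $\P[\tau^B<\infty]<\eps$.

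The process started in $\{0\}$ and restricted to $FB$ fills this set at time one with positive probability. A large infected set offers many independent attempts to fill a translate of $FB$. So by Lemma~\ref{L:large}, there is a $t$ such that $\eta^B_t$ contains a left translate of $FB$ with probability at least $1-\eps$.

Put $f(U):=|UB^{-1}|=|\{i:iB\cap U\neq\emptyset\}|$, and let $\eta^\dagger$ be the process with rates $a^\dagger$. By duality,
\[
\E[f(\eta^{\dagger\,U}_t)]=\sum_i\P[i\eta^B_t\cap U\neq\emptyset]
\geq(1-\eps)|UB^{-1}F^{-1}|\geq(1-\eps)(1+c)f(U).
\]
Iterating, and using $f(U)\leq|B||U|$, we get $r(a,\de)=r(a^\dagger,\de)>0$.\qed

\subsection{Extinction from large sets}

We turn to parts (b) and (c). By (a), we may assume that $\La$ is amenable. By Theorem~\ref{T:cont} and monotonicity, we may assume that $\de>0$ and replace $a$ by a symmetric truncation whose support generates a group containing the given subgroup. We replace $\La$ by that group. So from now on, $a$ is symmetric and the pairs with $a(i,j)>0$ form an amenable Cayley graph of finite degree and at least cubic growth.

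For $0<\la\leq1$, let $\P_\la$, $\theta(\la)$, and $q_n(\la)$ refer to the parameters $(\la a,\de/\la)$. By Theorem~\ref{T:cont}, the set of $\la$ with $\theta(\la)>0$ is an interval $(\la_{\rm c},1]$.

The next lemma bounds a pivotal count from below, uniformly over extinct clusters. This strategy is used for percolation in \cite{DT16,DERST26}.

\begin{lemma}{\bf(Cost of extinction)}\label{L:cost}
Let $\la_{\rm c}<\la_0<\la\leq1$. There is a $c>0$ such that $\P_\la[\tau^A\leq t]\leq e^{-c|A|/n}$ for all finite $A$, whenever
\begin{equation}\label{tn}
t\min\{q_n(\la_0),\,e^{|a|t}/n\}\leq\theta(\la_0)/2.
\end{equation}
\end{lemma}
\pf{} Work under $\P_\kappa$, with $\la_0\leq\kappa\leq\la$. Let $\zeta^x$ be the process started in $\{x\}$ that is thinned to a uniform subset of $n$ sites at each integer time at which it has more than $n$. Then
\begin{equation}\label{load}
\sum_x\P_\kappa[i\in\zeta^x_{u-}]=\E_\kappa\big[|\zeta^0_{u-}|\big]\leq ne^{|a|}\qquad(i\in\La,\ u>0).
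\end{equation}
If $\eta^x$ survives but $\zeta^x_t=\emptyset$, then at some integer time up to $t$ a thinning occurs and the retained set has no infinite path. So (\ref{tn}) gives $\P_\kappa[\zeta^x_t\neq\emptyset]\geq\theta(\la_0)/2$.

Let $\Ci$ be a fixed realization of the cluster of $A$, with time slices $\Ci_u$ and $\Ci_t=\emptyset$. Let $p(j,u)$ be the probability of a path from $(j,u)$ to $\La\times\{t\}$ that avoids $\Ci$. Put
\[
F(\Ci):=\int_0^t\sum_{i\in\Ci_u}\sum_j\kappa a(i,j)p(j,u)\,du
+\sum_{(i,u):\ i\in\Ci_{u-}\beh\Ci_u}p(i,u).
\]
By Russo's formula and (\ref{fresh}), with $\Ci$ now the random cluster of $A$,
\begin{equation}\label{russo}
-\kappa\frac{d}{d\kappa}\P_\kappa[\tau^A\leq t]=\E_\kappa[F(\Ci);\,\tau^A\leq t].
\end{equation}
The two terms of $F$ count the arrows whose insertion, and the recovery marks whose removal, would prevent extinction by time $t$.

To bound $F$, fix $\Ci$ again. If $x\in A$ and $\zeta^x_t\neq\emptyset$, then some path inside $\zeta^x$ starts in $\Ci$ and ends outside it. It leaves $\Ci$ for the last time from a site $i\in\zeta^x_{u-}$, either along an arrow or at a point where $i\in\Ci_{u-}\beh\Ci_u$. We take expectations and sum over $x\in A$. Mecke's formula, the independence of the past and future of time $u$, and (\ref{load}) give
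\[
|A|\,\theta(\la_0)/2\leq ne^{|a|}F(\Ci).
\]
Inserting this into (\ref{russo}) and integrating from $\la_0$ to $\la$ proves the lemma.\qed

\begin{lemma}{\bf(Nearly linear cost)}\label{L:lin}
Let $\la_{\rm c}<\la\leq1$. Then for all large $t$ and all finite $A$,
\[
\P_\la[\tau^A\leq t]\leq\exp\big(-|A|(\log t)^{-6/5}\big).
\]
\end{lemma}
\pf{} Put $x_k(\la):=-\log q_k(\la)$, and choose $\la_0\in(\la_{\rm c},\la)$. For large $k$, condition (\ref{tn}) holds with
\[
n:=\lfloor k^{1/20}\rfloor,\qquad t:=\max\big\{\sqrt{\log n},\ \tfrac12\theta(\la_0)e^{x_n(\la_0)}\big\}.
\]
Lemma~\ref{L:cost} and (\ref{tail}) then give
\[
q_k(\la)\leq\exp(-ck^{19/20})+\exp\big(-e^{c\sqrt{\log t}}\big).
\]
We use this three times, to obtain in turn the following bounds for every $\la\in(\la_{\rm c},1]$ and all large $k$:
\[
x_k(\la)\geq(\log\log k)^4,\qquad x_k(\la)\geq(\log k)^4,\qquad x_k(\la)\geq k^{9/10}.
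\]
The first follows from $t\geq\sqrt{\log n}$. Each of the others follows from the preceding bound, applied to $x_n(\la_0)$. By the last bound at $\la_0$, condition (\ref{tn}) holds for every large $t$ with $n=\lceil(2\log t)^{10/9}\rceil$. Since $10/9<6/5$, Lemma~\ref{L:cost} gives the claim.\qed

\subsection{Survival in finite sets}

\begin{proposition}{\bf(Long survival in a ball)}\label{P:ball}
There are $p,c>0$ and arbitrarily large integers $\rho$ such that the $(\La,a,\de)$-contact process, started in $\{0\}$ and restricted to $\B_\rho$, is alive at time $\exp(c\rho^{6/5})$ with probability at least $p$.
\end{proposition}
We need F\o lner sets that are well connected from within. Let $\partial U$ denote the edge boundary of $U$.

\begin{lemma}{\bf(Choice of F\o lner sets)}\label{L:fol}
There are a constant $C$ and finite connected sets $D$, of sizes $m\to\infty$ and with $|\partial D|/m\to0$, such that the following holds in the graph induced on $D$. The diameter is at most $Cm^{1/3}$, and for each $R\geq1$, the set $D$ can be partitioned into at most $C(1+m/R^3)$ cells of diameter at most $R$.
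\end{lemma}
\pf{} By the isoperimetric inequality of \cite{CS93}, at least cubic growth implies $|\partial U|\geq2c_0|U|^{2/3}$ for some $c_0>0$ and all finite $U$. Given $\eps>0$, let $D$ be a nonempty set of minimal size $m$ such that $|\partial D|\leq\eps m+c_0m^{2/3}$. It exists by amenability. Then $c_0m^{2/3}\leq\eps m$, so $|\partial D|\leq2\eps m$, and $m\to\infty$ as $\eps\to0$.

Let $U\sub D$ with $0<|U|\leq m/2$. By minimality, twice the number of edges from $U$ to $D\beh U$ is
\[
|\partial U|+|\partial(D\beh U)|-|\partial D|
\geq c_0\big(|U|^{2/3}+(m-|U|)^{2/3}-m^{2/3}\big)\geq\tfrac13c_0|U|^{2/3}.
\]
So the volumes $v(R)$ of the balls in $D$ around any point satisfy $v(R+1)\geq v(R)+cv(R)^{2/3}$ as long as $v(R)\leq m/2$. Hence $v(R)\geq cR^3$ or $v(R)>m/2$, which bounds the diameter. For the partition, take a maximal set of points at mutual distances greater than $R/2$, and assign each site to a nearest one.\qed

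\pf{ of Proposition~\ref{P:ball}} Take $D$ as in Lemma~\ref{L:fol}. For large $k$, put
\[
\la_k:=1-\sum_{l\geq k}l^{-2},\qquad t_k:=(3/2)^k.
\]
Let $Q_k$ be the $\P_{\la_k}$-probability that there is no path inside $D$ from $D\times\{0\}$ to $D\times\{t_k\}$. We claim that for all large $k$, uniformly in $D$,
\begin{equation}\label{fold}
Q_{k+1}\leq2e^{-m}+\exp\big(C(k+mk^{-2.7})\big)Q_k.
\end{equation}

Write $t:=t_{k+1}$ and $R:=\lceil k^{0.9}\rceil$, and fix a partition of $D$ into cells as in Lemma~\ref{L:fol}. We couple graphical representations $\omega$ and $\omega'$ on $D$, for $\la_k$ and $\la_{k+1}$. To obtain $\omega'$, we add independent arrows at rates $k^{-2}a(i,j)$ and delete some recovery marks. We can arrange that each segment $\{i\}\times[s-1,s]$, with $s$ an integer, is {\em cleared} of all marks with probability $ck^{-2}$, independently of $\omega$ and of the other segments. Indeed, the probabilities that a segment has a mark in $\omega'$ and in $\omega$ have ratio at most $1-ck^{-2}$, and Poisson laws conditioned to be positive are stochastically increasing in their parameter.

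Let $E$ and $E'\sub E$ be the events that there is no path from $D\times\{0\}$ to $D\times\{t\}$ in $\omega$ and $\omega'$, respectively. Then $\P[E']=Q_{k+1}$. Below, $s$ runs through the integers in $[t/3,2t/3]$, of which there are at least $t/4$. In $\omega$, let $\eta_s$ be the set of sites reached at time $s$ from $D\times\{0\}$, and let $\xi_s$ be the set of sites at time $s$ from which $D\times\{t\}$ is reached. Let $Y_s$ be the set of sites in $\eta_s$ whose cell meets $\xi_s$.

We first show that on $E'$, some $Y_s$ is likely to be small. Call $(i,s)$ {\em fast} if $\omega$ has a chain of $R$ successive arrows during $[s-1,s]$ that ends at $i$. This has probability at most $|a|^R/R!\leq k^{-3}/16$. The event $E'$ is decreasing in the arrows of $\omega$. So by the inequalities of Harris and Markov, given $E'$, there are at most $tmk^{-3}/8$ fast pairs with probability at least $\frac12$.

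Suppose that $i\in Y_s$ and $(i,s)$ is not fast. Then $i$ is within distance $R$ in $D$ of both $\eta_{s-1}$ and $\xi_s$. Take a self-avoiding route of length at most $2R$ between these sets that stays within distance $R$ of $i$. Given $\omega$, with probability at least $(ck^{-2}/R)^{4R+1}=e^{-o(k)}$, all its sites are cleared during $[s-1,s]$ and added arrows traverse it in order. In that case $E'$ fails. These events are independent for different $s$, and for sites $i$ at mutual distances greater than $2R$. Note that $|\B_{2R}|=e^{-o(k)}$. Therefore, if $\omega$ has at most $tmk^{-3}/8$ fast pairs and $|Y_s|>mk^{-3}$ for all $s$, then $\P[E'\,|\,\omega]\leq\exp(-tme^{-o(k)})\leq e^{-m}$. We conclude that
\begin{equation}\label{sprink}
\tfrac12Q_{k+1}\leq e^{-m}+\sum_s\P\big[E,\ |Y_s|\leq mk^{-3}\big].
\end{equation}

Let $\Wi$ be the family of sets that are a union of some cells and at most $mk^{-3}$ further sites of $D$. Then $\log|\Wi|\leq C(1+mk^{-2.7})$. On the event in (\ref{sprink}), some $W\in\Wi$ contains $\eta_s$ and avoids $\xi_s$, namely the union of $Y_s$ and the cells that do not meet $\xi_s$. The sets $\eta_s$ and $\xi_s$ are independent. {\em Since $a$ is symmetric}, $\xi_s$ has the law of $\eta_{t-s}$. Moreover, $\eta_u$ is stochastically decreasing in $u$, and both $s$ and $t-s$ are at most $t_k$. So for each $W$,
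\[
\P[\eta_s\sub W,\ \xi_s\cap W=\emptyset]
\leq\P[\eta_{t_k}\sub W]\;\P[\eta_{t_k}\cap W=\emptyset]\leq\P[\eta_{t_k}=\emptyset]=Q_k,
\]
where the second step is Harris' inequality. Summing over $s$ and $W$ proves (\ref{fold}).

To start the iteration, we apply Lemma~\ref{L:lin} at a fixed $\la\in(\la_{\rm c},1)$. The arrows leaving $D$ are independent of the representation inside $D$. Hence for large $k_0$,
\[
Q_{k_0}\exp\big(-|a|t_{k_0}|\partial D|\big)\leq\P_{\la_{k_0}}[\tau^D\leq t_{k_0}]\leq\exp(-mk_0^{-1.2}).
\]
We now apply (\ref{fold}) to $\max\{Q_k,e^{-m}\}$, from $k_0$ up to $k_1:=\lfloor m^{2/5}\rfloor$. This gives
\[
-\frac1m\log Q_{k_1}\geq k_0^{-1.2}-Ck_0^{-1.7}-|a|t_{k_0}\frac{|\partial D|}{m}-Cm^{-1/5}.
\]
Fixing $k_0$ large, we see that the right-hand side exceeds a constant $\kappa>0$ for all large $D$. By Harris' inequality, $Q_{k_1}$ is at least the product over $i\in D$ of the probabilities that the restricted process started in $\{i\}$ is dead at time $t_{k_1}$. So for some $i\in D$, that process is alive with probability at least $p:=1-e^{-\kappa}$. This remains true at $\la=1$. It remains to translate $i$ to the origin and take $\rho:=\lceil Cm^{1/3}\rceil$.\qed

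\subsection{Amenable lattices}

We use the balls of Proposition~\ref{P:ball} as long-lived sources of infection, much as stars are used in \cite{Pem92}. Put $t:=\lfloor\frac12\exp(c\rho^{6/5})\rfloor$. An infected site in a connected set of $n\geq2$ sites infects the whole set in unit time, using only paths inside it, with probability at least $\exp(-Cn\log n)$. If $n=O(\rho)$, then one of $t$ successive attempts of this kind succeeds with probability tending to one as $\rho\to\infty$.\medskip

\pf{ of Theorem~\ref{T:growth}~(b)} By this observation and Proposition~\ref{P:ball}, for large $\rho$, each $i\in\B_\rho$ belongs to $\eta^0_s$ for some integer $s\leq t$ with probability at least $p/2$. Using the strong Markov property $n$ times, we get
\[
\sum_{s=0}^{nt}\E\big[|\eta^0_s|\big]\geq(p/2)^n|\B_{n\rho}|\geq\big(pe^{c\rho}/2\big)^n.
\]
For large $\rho$, the right-hand side grows exponentially in $n$. Hence $r>0$.\qed

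\pf{ of Theorem~\ref{T:growth}~(c)} Fix a small $\eps>0$, then an integer $M$ with $(1-p)^M\leq\eps^2$, and then a large $\rho$. Let $(z_n)_{n\in\Z}$ be points at spacing $3\rho$ on a bi-infinite geodesic, with $z_0=0$. Put $V_k:=\{z_n:kM\leq n<(k+1)M\}$ and $U_k:=V_k\B_\rho$. Call $A\sub U_k$ {\em good} if the process started in $A$ and restricted to $U_k$ is alive at time $t$ with probability at least $1-\eps$.

The balls $z_n\B_\rho$ are disjoint. So the restricted process started in $V_k$ is alive at time $2t$ with probability at least $1-\eps^2$. By Markov's inequality, its state at any given time up to $t$ is good with probability at least $1-\eps$.

Now start from a good subset of $U_k$ and use only paths inside $z_{kM}\B_{10M\rho}$. By the observation above, $V_{k-1}\cup V_{k+1}$ is fully infected at some integer time up to $t$ with probability at least $1-2\eps$. Hence, with probability at least $1-4\eps$, the state at time $t$ contains good subsets of both $U_{k-1}$ and $U_{k+1}$.

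The regions used for $k$ and $k'$ are disjoint if $|k-k'|\geq7$. We apply the standard comparison with finitely dependent oriented percolation \cite[Section~4]{Dur95}. For small $\eps$, it shows that the pairs $(k,n)$ for which $\eta^{V_0}_{nt}$ contains a good subset of $U_k$ dominate a supercritical oriented percolation cluster. With positive probability, this cluster visits $k=0$ infinitely often. On that event the finite set $U_0$, and hence a.s.\ the origin, is infected at arbitrarily large times. Since the process started in $\{0\}$ covers $V_0$ with positive probability, it survives locally.\qed

\begin{thebibliography}{DERST26}\small

\bibitem[AJ07]{AJ07} M.~Aizenman and P.~Jung. On the critical behavior at the lower phase transition of the contact process. {\em ALEA} 3 (2007), 301--320.

\bibitem[BG90]{BG90} C.~Bezuidenhout and G.~Grimmett. The critical contact process dies out. {\em Ann.\ Probab.} 18 (1990), 1462--1482.

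\bibitem[BG94]{BG94} C.~Bezuidenhout and L.~Gray. Critical attractive spin systems. {\em Ann.\ Probab.} 22 (1994), 1160--1194.

\bibitem[BH25]{BH25} J.~B\"aumler and T.~Hutchcroft. A discontinuous percolation phase transition on the hierarchical lattice. arXiv:2512.12124.

\bibitem[BHK06]{BHK06} J.~van den Berg, O.~H\"aggstr\"om, and J.~Kahn. Some conditional correlation inequalities for percolation and related processes. {\em Random Structures Algorithms} 29 (2006), 417--435.

\bibitem[BN26]{BN26} S.A.~Bethuelsen and F.~Namugera. The truncation property and continuity for the long-range contact process on $\Z^d$. arXiv:2604.15753.

\bibitem[BSV20]{BSV20} S.A.~Bethuelsen, G.~Baptista da Silva, and D.~Valesin. Graph constructions for the contact process with a prescribed critical rate. arXiv:2005.00420.

\bibitem[CS26]{CS26} C.~Campailla and J.M.~Swart. Equivalence of finite and infinite survival and sharpness of the phase transition for additive particle systems. arXiv:2611.11441.

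\bibitem[CS93]{CS93} T.~Coulhon and L.~Saloff-Coste. Isop\'erim\'etrie pour les groupes et les vari\'et\'es. {\em Rev.\ Mat.\ Iberoamericana} 9 (1993), 293--314.

\bibitem[DERST26]{DERST26} S.~Diskin, P.~Easo, R.R.~Radhakrishnan, B.~Sudakov, and V.~Tassion. Supercritical sharpness of percolation. arXiv:2603.03257.

\bibitem[DT16]{DT16} H.~Duminil-Copin and V.~Tassion. A new proof of the sharpness of the phase transition for Bernoulli percolation and the Ising model. {\em Comm.\ Math.\ Phys.} 343 (2016), 725--745.

\bibitem[Dur95]{Dur95} R.~Durrett. Ten lectures on particle systems. In {\em Lecture Notes in Math.} 1608, Springer, 1995.

\bibitem[Fou77]{Fou77} J.J.F.~Fournier. Sharpness in Young's inequality for convolution. {\em Pacific J.\ Math.} 72 (1977), 383--397.

\bibitem[Hut16]{Hut16} T.~Hutchcroft. Critical percolation on any quasi-transitive graph of exponential growth has no infinite clusters. {\em C.\ R.\ Math.} 354 (2016), 944--947.

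\bibitem[LaP17]{LaP17} G.~Last and M.~Penrose. {\em Lectures on the Poisson Process.} Cambridge University Press, 2017.

\bibitem[LP16]{LP16} R.~Lyons and Y.~Peres. {\em Probability on Trees and Networks.} Cambridge University Press, 2016.

\bibitem[LS06]{LS06} T.M.~Liggett and J.E.~Steif. Stochastic domination: the contact process, Ising models and FKG measures. {\em Ann.\ Inst.\ H.\ Poincar\'e Probab.\ Statist.} 42 (2006), 223--243.

\bibitem[MSZ94]{MSZ94} G.J.~Morrow, R.B.~Schinazi, and Y.~Zhang. The critical contact process on a homogeneous tree. {\em J.\ Appl.\ Probab.} 31 (1994), 250--255.

\bibitem[OAI26]{OAI26} OpenAI. No percolation at criticality on quasi-transitive graphs. Preprint, September 2026, github.com/openai/math.

\bibitem[Pem92]{Pem92} R.~Pemantle. The contact process on trees. {\em Ann.\ Probab.} 20 (1992), 2089--2116.

\bibitem[Swa09]{Swa09} J.M.~Swart. The contact process seen from a typical infected site. {\em J.\ Theoret.\ Probab.} 22 (2009), 711--740. arXiv:math/0507578.

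\bibitem[Swa18]{Swa18} J.M.~Swart. A simple proof of exponential decay of subcritical contact processes. {\em Probab.\ Theory Related Fields} 170 (2018), 1--9.

\end{thebibliography}

\end{document}
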